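\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ep}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\TV}{\mathrm{TV}}

\begin{document}

\title[Steady states for soft chains]
{Non-equilibrium steady states for oscillator chains with soft interaction potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study an unpinned chain of $N$ particles whose two ends are coupled to Langevin heat baths. The potential of the $i$-th bond grows like $|r|^{a_i}$ with $0<a_i<1$, so that the restoring force vanishes at large elongation. For every $N$ and all temperatures, we prove that the chain has a unique steady state and converges to it at the rate $\exp(-ct^{a/(2-a)})$, where $a=\min_i a_i$. This exponent is optimal. The proof is an induction on the length, based on averaging over the equilibrium of the particles next to each bath. When the potentials have a common growth exponent in $(1,2)$, we show that the convergence is exponential.
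\end{abstract}

\maketitle

\section{Introduction}

Let $N\geq2$. The object of this paper is the following chain of oscillators between two heat baths:
\begin{equation}\label{chain}
\left\{\begin{aligned}
dr_i&=(p_{i+1}-p_i)\,dt, && 1\leq i\leq N-1,\\
dp_i&=\big[V_i'(r_i)-V_{i-1}'(r_{i-1})\big]dt, && 2\leq i\leq N-1,\\
dp_1&=\big[V_1'(r_1)-\gamma_1p_1\big]dt+\sqrt{2\gamma_1T_1}\,dW_1,\\
dp_N&=\big[-V_{N-1}'(r_{N-1})-\gamma_Np_N\big]dt+\sqrt{2\gamma_NT_N}\,dW_N.
\end{aligned}\right.
\end{equation}
Here $p_i\in\RR$ is the momentum of the $i$-th particle, $r_i\in\RR$ is the elongation of the $i$-th bond, and $W_1,W_N$ are independent standard Brownian motions. The friction constants $\gamma_1,\gamma_N$ and the temperatures $T_1,T_N$ are positive. We write $x=(r,p)\in\RR^{2N-1}$, denote the transition semigroup by $P_t$, and let
$$
H(x)=\sum_{i=1}^N\frac{p_i^2}{2}+\sum_{i=1}^{N-1}V_i(r_i)
$$
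be the energy. If $T_1=T_N=T$, the Gibbs measure $Z^{-1}e^{-H/T}dx$ is invariant. If $T_1\neq T_N$, an invariant probability measure is called a non-equilibrium steady state. In general it has no explicit form, and its existence is the first question in any study of heat conduction, see \cite{BLR}.

We are interested in soft bonds, for which $V_i(r)$ is of order $|r|^{a_i}$ with $0<a_i<1$. Our aim is to show that there is a unique steady state $\mu$ and that
\begin{equation}\label{aim}
\|P_t(x,\cdot)-\mu\|_{\TV}\leq Ce^{\theta H(x)}\exp\big(-ct^{a/(2-a)}\big),\qquad a=\min_i a_i.
\end{equation}

The exponent can be guessed as follows. A bond of length $R\gg1$ cuts the chain into two pieces and drags each of them through its bath with a force of order $R^{a-1}$. The dissipated power is of order $R^{2a-2}$. Hence a state of energy $R^a$ survives for a time $R^{2-a}$.

The harmonic chain was solved by Rieder, Lebowitz and Lieb \cite{RLL}. For anharmonic chains, Eckmann, Pillet and Rey-Bellet \cite{EPR} constructed the steady state when the potentials are asymptotically quadratic, and Eckmann and Hairer \cite{EH} treated faster polynomial growth. Rey-Bellet and Thomas \cite{RT} proved exponential convergence by a scaling argument at high energy. Their method was carried over to Langevin baths by Carmona \cite{Ca} and to networks by Cuneo, Eckmann, Hairer and Rey-Bellet \cite{CEHR}. Systems that dissipate energy slowly are more delicate. Hairer and Mattingly \cite{HM} constructed the steady state for three strongly pinned oscillators, and chains of three and four rotors were treated in \cite{CEP} and \cite{CE}. Hairer \cite{H2} studied a system of two harmonically coupled oscillators, including the case of weak pinning. Sublinear potentials are covered by Douc, Fort and Guillin \cite{DFG} when every degree of freedom is damped.

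However, the results for chains of arbitrary length in \cite{EPR,EH,RT,Ca,CEHR} all require the interaction to grow at least quadratically. To the best of our knowledge, the existence of a steady state for a long chain has been open for every subquadratic power law, for instance for $V_i(r)=(1+r^2)^{a/2}$ with $0<a<2$. We settle this problem for the unpinned chain \eqref{chain} and every $a\in(0,1)\cup(1,2)$. No convexity is needed, and in the sublinear range the exponents of the bonds may differ. The borderline case $a=1$ and chains with pinning are not covered by our results.

The main difficulty lies in the range $a<1$. There the dissipated power tends to zero as the energy grows, while each bath still exchanges energy with the chain at a rate of order one. Moreover, two long bonds isolate a fragment which swings back and forth and passes at a high speed $u$ through the block of particles attached to a bath. Heuristically, a passage changes the energy of the fragment by a fluctuating amount of order $|u|^{a-1}$ with mean of order $|u|^{2a-2}$. The drag described above removes only $|u|^{3-2/a}$ per swing, which is smaller than this mean when $a<1/2$. Thus one has to know the sign of the mean response of a nonlinear block to a rapidly varying force.

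We obtain this sign from an energy identity for the Gibbs measure of the block. The block is a shorter chain with one bath, so its mixing properties are available by induction on $N$. About the rest of the chain we only use that its forces are bounded. Correcting the energy by averaging in order to build a Lyapunov function is an idea of Hairer and Mattingly \cite{HM}. Sums of exponentials of corrected energies were used in \cite{CEP,CE}, and correctors given by Poisson equations are classical in stochastic averaging, see e.g.\ \cite{PV}.

Section 2 contains the assumptions and the statements. The sublinear case is proved in Section 3, and Section 4 gives examples. The Appendix contains the proofs of the regularity properties of the semigroup and of the result for $1<a<2$.

Throughout, $C$ and $c$ are positive constants whose values may vary. They may depend on the parameters of the chain, but not on the time or on the point of the phase space. We write $\jb{z}=(1+|z|^2)^{1/2}$.

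\section{Main results}

The potentials $V_1,\dots,V_{N-1}$ are smooth and satisfy the following conditions.

\medskip\noindent
$(\mathbf{H}_1)$ For each $i$ there is $a_i\in(0,2)$ such that
$$
|V_i^{(m)}(r)|\leq C_m\jb{r}^{a_i-m}\quad\text{for all } m\geq1,\ r\in\RR,
$$
and $rV_i'(r)\geq c|r|^{a_i}$ for all large $|r|$.

\medskip\noindent
$(\mathbf{H}_2)$ There is an integer $M\geq2$ such that for all $i$ and $r\in\RR$,
$$
\sum_{m=2}^M|V_i^{(m)}(r)|\geq c\jb{r}^{-M}.
$$

\begin{remark}
(1) By $(\mathbf{H}_1)$ the drift in \eqref{chain} is globally Lipschitz, so the equation has a unique global solution. After adding constants we may assume that $V_i\geq1$. Then $c\jb r^{a_i}\leq V_i(r)\leq C\jb r^{a_i}$.

(2) Condition $(\mathbf{H}_2)$ is a quantitative form of the usual non-degeneracy condition, which lets the noise propagate along the chain. It allows inflection points, and these cannot be avoided when $a_i<1$.
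\end{remark}

The main result is the following.

\begin{theorem}\label{main}
Suppose that $(\mathbf{H}_1)$ and $(\mathbf{H}_2)$ hold with $a_i\in(0,1)$ for all $i$. Put $a=\min_ia_i$ and $\kappa=a/(2-a)$.

(i) The system \eqref{chain} has a unique invariant probability measure $\mu$, and $H$ has a finite exponential moment under $\mu$. For every $\theta>0$ there are $C,c>0$ such that
\begin{equation}\label{rate}
\|P_t(x,\cdot)-\mu\|_{\TV}\leq Ce^{\theta H(x)}e^{-ct^{\kappa}},\qquad x\in\RR^{2N-1},\ t\geq0.
\end{equation}

(ii) If $\kappa$ is replaced by a larger number, then \eqref{rate} fails for every choice of $\theta,C,c>0$.
\end{theorem}

For superlinear potentials the dissipated power grows with the energy, and the convergence is faster. The proof of the next theorem is given in the Appendix.

\begin{theorem}\label{main2}
Suppose that $(\mathbf{H}_1)$ and $(\mathbf{H}_2)$ hold with $a_i=a\in(1,2)$ for all $i$. Then \eqref{chain} has a unique invariant probability measure $\mu$, and for every $\theta>0$ the estimate \eqref{rate} holds with $\kappa=1$.
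\end{theorem}

\section{Proof of the Main Result}

The proof of Theorem \ref{main} has four steps. We first reduce \eqref{rate} to the construction of a Lyapunov function. We then estimate the semigroup of a block of particles attached to one bath. Next we use this semigroup to correct the energy of the remaining particles, so that its drift becomes negative. Finally we combine the corrected energies of all blocks and conclude by induction.

In this section $(\mathbf{H}_1)$ and $(\mathbf{H}_2)$ hold with all $a_i\in[a,1)$, and $\kappa=a/(2-a)$. The generator of \eqref{chain} is
$$
L=\sum_{i=1}^{N-1}\Big[(p_{i+1}-p_i)\partial_{r_i}+V_i'(r_i)(\partial_{p_i}-\partial_{p_{i+1}})\Big]+L_1+L_N,
\qquad L_b=\gamma_b\big(T_b\partial_{p_b}^2-p_b\partial_{p_b}\big).
$$
For the induction we also need the \emph{one-bath chain}, obtained by deleting the right bath. It has the invariant probability measure $Z^{-1}e^{-H/T_1}dx$. The one-bath chain with one particle is an Ornstein--Uhlenbeck process.

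\subsection{Some a-priori estimates}

The following lemma is proved in the Appendix, for all $a_i\in(0,2)$.

\begin{lemma}\label{reg}
For a chain with one or two baths the following hold.

(i) For every multi-index $\beta$ and $m\geq0$ there is $C$ such that, for all measurable $\psi$,
$$
|\partial^\beta P_1\psi(x)|\leq C\jb x^{C}\sup_y\jb y^{-m}|\psi(y)|.
$$

(ii) There is a probability measure $\nu$ such that, for every compact set $K$ and all sufficiently large $t$, we have $P_t(x,\cdot)\geq c_{K,t}\,\nu$ for $x\in K$, with $c_{K,t}>0$.
\end{lemma}

\begin{lemma}\label{crit}
Consider a chain with $N\geq2$ particles and one or two baths. Suppose that for some $\theta>0$ there is a smooth function $\cV\geq1$ such that
\begin{equation}\label{lyap}
|\log\cV-\theta H|\leq C\sqrt H,\qquad L\cV\leq C-cH^{2-2/a}\,\cV.
\end{equation}
Then there is a unique invariant probability measure $\mu$, we have $\int e^{\theta H/2}d\mu<\infty$, and \eqref{rate} holds with $2\theta$ in place of $\theta$.
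\end{lemma}

\begin{proof}
We use the following result from \cite[Section 3]{DFG}. Assume that compact sets are petite and that a skeleton chain is irreducible. Let $\cV\geq1$ be smooth with compact sublevel sets and $L\cV\leq C-\varphi(\cV)$. Here $\varphi$ is positive, increasing, concave and differentiable, with $\varphi(v)\to\infty$ and $\varphi'(v)\to0$ as $v\to\infty$. Then there is a unique invariant probability measure $\mu$, the function $\varphi(\cV)$ is $\mu$-integrable, and
$$
\|P_t(x,\cdot)-\mu\|_{\TV}\leq \frac{C\,\cV(x)}{\varphi(\Psi^{-1}(t))},\qquad \Psi(v)=\int_1^v\frac{ds}{\varphi(s)}.
$$
The first two assumptions follow from Lemma \ref{reg}(ii). By \eqref{lyap} we may take
$\varphi(v)=c(v+v_0)[\log(v+v_0)]^{2-2/a}$ with $v_0$ large. For large $v$ we have $\Psi(v)\leq C(\log v)^{2/a-1}$ and $\varphi(v)\geq\sqrt v$. Since $2/a-1=1/\kappa$, the assertions follow.
\end{proof}

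\subsection{The equation of an isolated block}

Fix $1\leq k\leq N-1$. The \emph{left block of size $k$} consists of the variables
$$
\zeta=\zeta_k=(r_1,\dots,r_{k-1},p_1,\dots,p_k),
$$
and has the energy $H_k=\sum_{i\leq k}p_i^2/2+\sum_{i<k}V_i(r_i)$. If the $k$-th bond is removed, the block evolves as a one-bath chain. We denote its generator by $\cL$, its semigroup by $Q_t$, and its Gibbs measure by $\pi$. In this subsection and the next we write $\gamma=\gamma_1$ and $T=T_1$. We call the block \emph{mixing} if
\begin{equation}\label{mix}
\|Q_t(\zeta,\cdot)-\pi\|_{\TV}\leq Ce^{H_k(\zeta)}e^{-ct^\kappa}.
\end{equation}

Let $G$ be a smooth function of $\zeta$ depending on some parameters, and let $w>0$ be a function of these parameters. We write $G\preceq w$ if for every multi-index $\beta$ there is $C_\beta$, independent of the parameters, such that
$$
|\partial_\zeta^\beta G|\leq C_\beta\jb\zeta^{C_\beta}\,w .
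$$

\begin{lemma}\label{decay}
Suppose that the block is mixing. If $G\preceq w$, then for every $n\geq0$,
$$
Q_t\big(G-\pi(G)\big)\preceq(1+t)^{-n}w,
$$
where $t\geq0$ is regarded as an additional parameter.
\end{lemma}

\begin{proof}
We may assume that $w=1$ and $\pi(G)=0$. Use \eqref{mix} when $ct^\kappa\geq2H_k$, and the trivial bound otherwise. This gives, for every $n$,
$$
\|Q_t(\zeta,\cdot)-\pi\|_{\TV}\leq C_n(1+H_k)^{n/\kappa}(1+t)^{-n}.
$$
For integers $m\geq1$ we have $\cL(1+H_k)^m\leq C_m(1+H_k)^{m-1}$. Hence $Q_t(1+H_k)^m\leq C_m(1+H_k+t)^m$, by induction on $m$. The Cauchy--Schwarz inequality now yields
$$
|Q_tG|\leq C\big(Q_tG^2+\pi(G^2)\big)^{1/2}\|Q_t(\zeta,\cdot)-\pi\|_{\TV}^{1/2}\leq C_n\jb\zeta^{C_n}(1+t)^{-n}.
$$
For $t\geq1$ the bounds on the derivatives follow from $Q_tG=Q_1(Q_{t-1}G)$ and Lemma \ref{reg}(i). For $t\leq1$ they follow from the chain rule. Indeed, the noise is additive and the derivatives of the drift are bounded, so all derivatives of the stochastic flow are bounded for $t\leq1$.
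\end{proof}

\subsection{Estimates of the corrector}

We keep $k$ fixed and write
$$
r=r_k,\quad u=p_{k+1},\quad \alpha=a_k,\quad F=V_k',\quad f=\jb r^{\alpha-1},\quad
\rho=\rho(r,u)=(1+r^2+u^2)^{1/2}.
$$
Note that $|F(r)|\leq Cf$ and $\rho^{\alpha-1}\leq f$. Fix a smooth function $\chi:\RR\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$.

\begin{lemma}\label{int}
(i) For $0\leq b<1$ and $b'\geq0$,
$$
\int_0^\infty\jb{r+ut}^{-b}\rho(r+ut,u)^{-b'}(1+t)^{-3-b'}dt\leq C\rho^{-b-b'}.
$$

(ii) Put $J_j[\psi]=\int_0^\infty F^{(j)}(r+ut)\psi(t)\,dt$. If $|\psi|+|\psi'|+|\psi''|\leq(1+t)^{-7}$, then
$$
|J_1[\psi]|\leq Cf\rho^{-1},\qquad |J_j[t^j\psi]|\leq C\rho^{\alpha-1-j},\quad j=0,1,2.
$$
\end{lemma}

\begin{proof}
We may assume that $\rho\geq2$, so that $\rho$ is comparable to $\max\{|r|,|u|\}$.

(i) Since $\rho(r,u)\leq(1+t)\rho(r+ut,u)$, it suffices to consider $b'=0$. For $u\neq0$ we have
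\begin{equation}\label{elem}
\int_0^\infty|r+ut|^{-b}(1+t)^{-2}dt\leq C|u|^{-b},
\end{equation}
which settles the case $|u|\geq|r|$. Let $|u|<|r|$ and $t_0=|r|/(2|u|)\in(0,\infty]$. For $t\leq t_0$ we have $|r+ut|\geq|r|/2$. For $t>t_0$ we use $(1+t)^{-1}\leq t_0^{-b}$ and \eqref{elem}. Both parts are bounded by $C|r|^{-b}$.

(ii) By (i), $|J_0[\psi]|\leq C\rho^{\alpha-1}$ whenever $|\psi|\leq(1+t)^{-3}$. If $|u|\geq|r|$, the claims follow from integration by parts:
$$
J_1[\psi]=-u^{-1}\big(F(r)\psi(0)+J_0[\psi']\big),\qquad
J_j[t^j\psi]=(-u)^{-j}J_0\big[(t^j\psi)^{(j)}\big].
$$
Let $|u|<|r|$, let $\psi_1$ be either $\psi$ or $t^j\psi$, and put $\omega(t)=\chi(4ut/r)$. On the support of $\omega$ we have $|r+ut|\geq|r|/2$, so $|J_j[\omega\psi_1]|\leq C|r|^{\alpha-1-j}$. The function $\psi_2=(1-\omega)\psi_1$ vanishes if $u=0$. Otherwise it is supported in $t\geq|r|/(4|u|)$, and therefore $|\psi_2^{(j)}|\leq C|u/r|^j(1+t)^{-3}$. Hence
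$$
|J_j[\psi_2]|=|u|^{-j}\big|J_0[\psi_2^{(j)}]\big|\leq C|r|^{-j}\rho^{\alpha-1}.
$$
Thus $|J_j[\psi_1]|\leq C\rho^{\alpha-1-j}$, which gives both claims.
\end{proof}

The particles outside the block supply energy to it at the rate $F(r)p_k$. The next proposition shows that, up to a bounded corrector, this transfer has a definite sign.

\begin{proposition}\label{corr}
Suppose that the block is mixing. There are $\ep\in(0,1)$, $\rho_0>0$ and a smooth function $\Theta(\zeta,r,u)$ with the following properties. We have $|\Theta|\leq2$, and the first and second derivatives of $\Theta$ grow at most polynomially. In the region
\begin{equation}\label{region}
\rho\geq\rho_0,\qquad \jb\zeta\leq\rho^\ep,
\end{equation}
we have $|\partial_u\Theta|+|\partial_u^2\Theta|\leq1$ and
\begin{multline}\label{key}
-Fp_k+\big(\cL+F\partial_{p_k}+(u-p_k)\partial_r\big)\Theta+\frac\gamma2(\partial_{p_1}\Theta)^2\\
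+\rho^\ep\big(|\partial_u\Theta|+|\partial_u^2\Theta|\big)\leq-c\rho^{2\alpha-2}.
\end{multline}
\end{proposition}

\begin{proof}
For a function $G(\zeta,r,u)$ whose derivatives of all orders grow at most polynomially, put
$$
\mathcal KG(\zeta,r,u)=\int_0^\infty Q_t\big[G(\cdot,r+ut,u)-\pi(G(\cdot,r+ut,u))\big](\zeta)\,dt.
$$
We use $\mathcal K$ only when all $(r,u)$-derivatives of $G$, including $G$ itself, are $\preceq1$. Lemma \ref{decay} then allows us to differentiate under the integral. The $t$-derivative of the integrand is its image under $\cL+u\partial_r$, so
\begin{equation}\label{poisson}
(\cL+u\partial_r)\mathcal KG=-G+\pi(G).
\end{equation}

\emph{Step 1. The first corrector.} Let $\phi_t=Q_tp_k$. Since $\pi(p_k)=0$, we have $\phi_t\preceq(1+t)^{-n}$ for all $n$. The same holds for $\partial_t^j\phi_t=\cL^j\phi_t$. Put
$$
g=\mathcal K(Fp_k)=\int_0^\infty F(r+ut)\phi_t\,dt .
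$$
Lemma \ref{int}(ii), applied to multiples of $\psi(t)=\partial_\zeta^\beta\phi_t(\zeta)$, gives
\begin{equation}\label{g}
g\preceq\rho^{\alpha-1},\qquad \partial_rg\preceq f\rho^{-1},\qquad
\partial_ug\preceq\rho^{\alpha-2},\qquad\partial_u^2g\preceq\rho^{\alpha-3}.
\end{equation}
Let $\partial$ denote any partial derivative of order at least one in $(r,u)$. Since $|\partial F|\leq C\jb r^{\alpha/2-1}$, Lemma \ref{int}(i) also gives
\begin{equation}\label{crude}
\partial g\preceq\rho^{\alpha/2-1}.
\end{equation}

\emph{Step 2. The second order terms.} Put
$$
S=-F\partial_{p_k}g+\frac\gamma2(\partial_{p_1}g)^2,\qquad
g_1=\mathcal KS-\frac1{2T}\pi(g^2),\qquad D(r,u)=\pi\big((\partial_{p_1}g)^2\big).
$$
By \eqref{g} and \eqref{crude},
$$
S\preceq f\rho^{\alpha-1},\qquad \partial S\preceq\jb r^{\alpha/2-1}\rho^{\alpha-1}+f\rho^{\alpha/2-1}.
$$
Hence Lemmas \ref{decay} and \ref{int}(i) yield
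\begin{equation}\label{g1}
g_1\preceq\rho^{2\alpha-2},\qquad \partial g_1\preceq\rho^{3\alpha/2-2}.
\end{equation}
Integration by parts under the Gibbs measure gives $\pi(g\cL g)=-\gamma TD$ and $\pi(p_kg)=T\pi(\partial_{p_k}g)$. Multiply the equation $(\cL+u\partial_r)g=-Fp_k$ by $g/T$ and integrate against $\pi$. We obtain the energy identity
$$
-F\pi(\partial_{p_k}g)=-\gamma D+\frac1{2T}u\partial_r\pi(g^2).
$$
Thus $\pi(S)=-\frac\gamma2D+\frac1{2T}u\partial_r\pi(g^2)$, and \eqref{poisson} gives
\begin{equation}\label{second}
(\cL+u\partial_r)g_1=-S-\frac\gamma2D.
\end{equation}

\emph{Step 3. A lower bound for $D$.} The function $\xi=\sum_{i<k}r_i-\gamma^{-1}\sum_{i\leq k}p_i$ satisfies $\cL\xi=p_k$. Therefore $\int_0^\infty\phi_t\,dt=\pi(\xi)-\xi$. Consequently $\psi(t)=\pi(\partial_{p_1}\phi_t)$ satisfies
$$
\int_0^\infty\psi(t)\,dt=\frac1\gamma,\qquad|\psi(t)|\leq C(1+t)^{-4}.
$$
Let $K\geq2$ and $|r|\geq K|u|$. For $t\leq K/2$ we have $|F(r+ut)-F(r)|\leq Cft/K$. For $t>K/2$ we have $|\psi(t)|\leq CK^{-1}(1+t)^{-3}$. By Lemma \ref{int}(i),
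$$
\Big|\pi(\partial_{p_1}g)-\frac{F(r)}\gamma\Big|\leq\int_0^\infty|F(r+ut)-F(r)|\,|\psi(t)|\,dt\leq\frac{Cf}K,
$$
with $C$ independent of $K$. Since $|F(r)|\geq cf$ for large $|r|$, we can fix $K$ such that
\begin{equation}\label{D}
D\geq\pi(\partial_{p_1}g)^2\geq cf^2\qquad\text{if }|r|\geq K|u|\text{ and }\rho\text{ is large}.
\end{equation}

\emph{Step 4. The region $|r|\leq K|u|$.} Here we only know that $D\geq0$. We transfer to this region a part of the dissipation in \eqref{D}. For $\sigma>0$ let
$$
h(r,u)=-\sigma\,(1-\chi(u))\,u|u|^{\alpha-3}\,\chi\Big(\frac r{Ku}\Big)\int_0^r\jb s^{\alpha-1}ds .
$$
On the support of $h$ the quantities $|u|$ and $\rho$ are comparable, and so
\begin{equation}\label{h}
|h|\leq C\rho^{2\alpha-2},\qquad|\partial_rh|\leq Cf\rho^{\alpha-2},\qquad
|\partial_uh|+|\partial_u^2h|\leq C\rho^{2\alpha-3}.
\end{equation}
Let $\rho$ be large. For $|r|\leq K|u|$ we have $u\partial_rh=-\sigma|u|^{\alpha-1}f$. For $K|u|\leq|r|\leq2K|u|$ we have $u\partial_rh\leq C\sigma f^2$, with $C$ independent of $\sigma$. Elsewhere $h$ vanishes. By \eqref{D} we can fix $\sigma$ so small that
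\begin{equation}\label{neg}
-\frac\gamma2D+u\partial_rh\leq-cf\rho^{\alpha-1}\qquad\text{for all large }\rho.
\end{equation}

\emph{Step 5. Conclusion.} Put $\Theta_0=-g+g_1+h$. By \eqref{poisson} and \eqref{second},
$$
-Fp_k+\big(\cL+F\partial_{p_k}+(u-p_k)\partial_r\big)\Theta_0+\frac\gamma2(\partial_{p_1}\Theta_0)^2
=-\frac\gamma2D+u\partial_rh+\mathcal R,
$$
where
$$
\mathcal R=F\partial_{p_k}g_1-p_k\partial_r\Theta_0-\gamma\,\partial_{p_1}g\,\partial_{p_1}g_1+\frac\gamma2(\partial_{p_1}g_1)^2.
$$
Let $\eta=\min\{\alpha/2,1-\alpha\}>0$. By \eqref{g}, \eqref{g1} and \eqref{h}, there is $m$ such that
\begin{align*}
|\mathcal R|+|\partial_u\Theta_0|+|\partial_u^2\Theta_0|
&\leq C\jb\zeta^m\big(f\rho^{2\alpha-2}+f\rho^{-1}+\rho^{3\alpha/2-2}\big)\\
&\leq C\jb\zeta^m\rho^{-\eta}\,f\rho^{\alpha-1},
\end{align*}
and $|\Theta_0|\leq C\jb\zeta^m\rho^{-\eta}$. Choose $\ep$ with $(m+1)\ep<\eta$, and then $\rho_0$ large. In the region \eqref{region} we then have $|\Theta_0|<1$ and $|\partial_u\Theta_0|+|\partial_u^2\Theta_0|\leq1$. Moreover, \eqref{neg} shows that $\Theta_0$ satisfies \eqref{key} there. The function $\Theta=\Theta_0\chi(\Theta_0)$ has all the required properties.
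\end{proof}

\subsection{The Lyapunov function}

The reflection $(r_i,p_i)\mapsto(r_{N-i},-p_{N+1-i})$ maps \eqref{chain} to a chain of the same type with the baths exchanged. Hence everything above applies to the \emph{right block of size $l$}, formed by the last $l$ particles. We mark the objects associated with right blocks by a tilde.

\begin{proposition}\label{lyapprop}
Consider a chain with $N\geq2$ particles and one or two baths. Suppose that all blocks of size at most $N-1$ that are attached to a bath are mixing. Then for every sufficiently small $\theta>0$ there is a smooth function $\cV\geq1$ satisfying \eqref{lyap}.
\end{proposition}

\begin{proof}
We write the proof for two baths. For one bath, let the index $l$ below take only the value $0$, and set $\gamma_N=0$.

Assume that $8\theta\max\{T_1,T_N\}\leq1$. For $1\leq k\leq N-1$ let $\Theta_k=\Theta(\zeta_k,r_k,p_{k+1})$ be the function of Proposition \ref{corr}, and let $\rho_k=\rho(r_k,p_{k+1})$. That proposition remains true when $\ep$ is decreased, so we use one $\ep$ for all blocks. From now on we put $\Theta_0=H_0=0$ and $H_N=H$. Define
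$$
b_0(E)=0,\qquad b_k(E)=E^{\delta_k},\quad\delta_k=(a\ep/4)^{N-k},\qquad 1\leq k\leq N.
$$
For $0\leq k,l\leq N-1$ with $k+l\leq N$ the two blocks are disjoint, so that
$$
E_{kl}=H-H_k-\tilde H_l+\Theta_k+\tilde\Theta_l+5\geq1.
$$
Summing over these pairs, we define
$$
\cV=\sum_{k,l}\cV_{kl},\qquad\cV_{kl}=\Phi_{kl}(E_{kl}),\qquad
\Phi_{kl}(E)=\exp\big(\theta[E+b_k(E)+b_l(E)]\big).
$$
Since $\cV_{00}=e^{\theta(H+5)}$ and $\delta_{N-1}\leq1/4$, the first estimate in \eqref{lyap} holds. It remains to prove that $L\cV\leq-cH^{2-2/a}\cV$ for large $H$. In the rest of the proof $H$ is large, and $b_k$ stands for $b_k(H)$.

\emph{Step 1. Active indices.} Let $G_k=b_k-H_k$ and $G_*=\max_{0\leq k\leq N-1}G_k$. Then $G_*\geq G_0=0$. At a given point, call $k$ \emph{active} if $G_k\geq G_*-b_1/2$. Every active $k$ satisfies
\begin{equation}\label{active}
H_k\leq2b_k,\qquad H_{k+1}-H_k\geq b_{k+1}/3.
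\end{equation}
The first bound is trivial for $k=0$ and follows from $G_*\geq0$ otherwise. For $k\leq N-2$ the second follows from $G_{k+1}\leq G_k+b_1/2$. For $k=N-1$ it follows from the first, because $H_N=b_N=H$.

We have $H_{k+1}-H_k\leq C\rho_k^2$ for $k\geq1$. Hence every active $k\geq1$ satisfies
\begin{equation}\label{sep}
\rho_k\geq cH^{\delta_{k+1}/2},\qquad
\jb{\zeta_k}\leq CH^{\delta_k/a}=CH^{\ep\delta_{k+1}/4}\leq\rho_k^\ep.
\end{equation}
Thus $(\zeta_k,r_k,p_{k+1})$ lies in the region \eqref{region}.

Define $\tilde G_l$, $\tilde G_*$ and active indices $l$ in the same way. If $k$ and $l$ are both active, then $k+l\leq N$. Indeed, otherwise the right block contains the bond $k$ and the particle $k+1$. Then \eqref{active} gives $2b_l\geq b_{k+1}/3$, so $l\geq k+1$. By symmetry $k\geq l+1$, which is a contradiction.

\emph{Step 2. The other terms are negligible.} We always have $E_{kl}\leq H+9$. If $k$ and $l$ are active, then also $E_{kl}\geq H-4H^{1/4}$, and hence $b_j(E_{kl})\geq b_j-C$ for $j\leq N-1$. Applying this to a pair that maximizes $G_k$ and $\tilde G_l$, we get
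$$
\cV_{kl}\leq Ce^{\theta(H+G_k+\tilde G_l)}\ \text{ for all pairs},\qquad
\cV\geq ce^{\theta(H+G_*+\tilde G_*)}.
$$
Moreover $|L\cV_{kl}|\leq CH^C\cV_{kl}$. Therefore
\begin{equation}\label{inactive}
\cV_{kl}+|L\cV_{kl}|\leq CH^Ce^{-\theta b_1/2}\,\cV\qquad\text{if $k$ or $l$ is not active}.
\end{equation}

\emph{Step 3. The drift of an active term.} Let $k$ and $l$ be active, and write $E=E_{kl}$ and $\Phi=\Phi_{kl}$. Since $E$ is large, $\Phi'(E)\geq\theta\Phi(E)$ and $\Phi''(E)\leq2\theta\Phi'(E)$. By the choice of $\theta$,
$$
L\cV_{kl}\leq\Phi'(E)\Big[LE+\frac{\gamma_1}4(\partial_{p_1}E)^2+\frac{\gamma_N}4(\partial_{p_N}E)^2\Big].
$$
We have $LH=L_1H+L_NH$, and $L_1H-LH_k=-V_k'(r_k)p_k$ for $k\geq1$. The forces acting on the particle $k+1$ through its bonds are bounded. The function $\Theta_k$ depends on $p_N$ only when $k=N-1$, and then through $u$. The same holds for $\tilde\Theta_l$ and $p_1$. Using $(s+s')^2\leq2s^2+2s'^2$ and $|\partial_u\Theta_k|\leq1$, we see that the square bracket is at most $A_k+\tilde A_l$, where
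$$
A_0=\gamma_1\big(T_1-p_1^2/2\big)
$$
and, for $k\geq1$, in the notation of Proposition \ref{corr},
\begin{multline*}
A_k=-Fp_k+\big(\cL+F\partial_{p_k}+(u-p_k)\partial_r\big)\Theta_k+\frac{\gamma_1}2(\partial_{p_1}\Theta_k)^2\\
+C\big(1+1_{\{k=N-1\}}\gamma_N|p_N|\big)\big(|\partial_u\Theta_k|+|\partial_u^2\Theta_k|\big).
\end{multline*}

If $k=0$, then $p_1^2\geq2b_1/3$ by \eqref{active}, and so $A_0\leq-\gamma_1p_1^2/4$.

Let $k\geq1$, and disregard for a moment the term containing $\gamma_N|p_N|$. By \eqref{sep}, \eqref{key} and $\rho_k\leq CH^{1/a_k}$, we have
$$
A_k\leq-c\rho_k^{2a_k-2}\leq-cH^{2-2/a_k}\leq-cH^{2-2/a}.
$$
The disregarded term occurs only for $k=N-1$, and then $l\in\{0,1\}$. If $l=1$, then $|p_N|\leq2H^{\delta_1/2}$, while $\rho_k^\ep\geq cH^{\ep/2}$. So this term is covered by the last term on the left of \eqref{key}. If $l=0$, it is at most $C|p_N|$. In this case $|p_N|$ is large, and the term is absorbed by one half of $\tilde A_0\leq-\gamma_Np_N^2/4$.

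The right block is treated symmetrically. We conclude that
$$
L\cV_{kl}\leq-cH^{2-2/a}\cV_{kl}\qquad\text{if $k$ and $l$ are active}.
$$
Together with \eqref{inactive}, this proves the proposition.
\end{proof}

\subsection{The proof of the main result}

\begin{proof}[Proof of Theorem \ref{main}]
(i) We show by induction on $n$ that every one-bath chain with $n$ particles, satisfying $(\mathbf H_1)$ and $(\mathbf H_2)$ with exponents in $[a,1)$, obeys \eqref{mix}. For $n=1$ it is an Ornstein--Uhlenbeck process, and the claim is clear. If the claim holds for all sizes smaller than $n$, then Proposition \ref{lyapprop} and Lemma \ref{crit} give it for $n$, since the unique invariant measure is the Gibbs measure.

Hence all blocks of \eqref{chain} are mixing. Applying Proposition \ref{lyapprop} and Lemma \ref{crit} once more, now with two baths, we obtain (i) for all small $\theta$. It then holds for all $\theta>0$.

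(ii) Choose $j$ with $a_j=a$. For large $R$, start from the point $x_R$ at which $r_j=R$ and all other coordinates vanish. Then $E=H(x_R)$ is comparable to $R^a$. Let $t_R=\delta R^{2-a}$, where $\delta>0$ will be fixed below. Since $L\cV\leq C$, optional stopping and \eqref{lyap} give
$$
\PP\Big(\sup_{t\leq t_R}H(x_t)\geq2E\Big)\leq\frac{\cV(x_R)+Ct_R}{\inf_{\{H\geq2E\}}\cV}\longrightarrow0\qquad\text{as }R\to\infty.
$$
Put $B=\sqrt{2T_N/\gamma_N}\,W_N-\sqrt{2T_1/\gamma_1}\,W_1$. With probability tending to one, we have $H\leq2E$ and $|B|\leq R/4$ on $[0,t_R]$. We work on this event. In particular $|p_i|\leq CR^{a/2}$ for all $i$.

Let $\ell=\sum_ir_i$. For every $k$, equation \eqref{chain} gives
\begin{equation}\label{balance}
d\Big(\ell-\frac1{\gamma_1}\sum_{i\leq k}p_i+\frac1{\gamma_N}\sum_{i>k}p_i\Big)
=-\Big(\frac1{\gamma_1}+\frac1{\gamma_N}\Big)V_k'(r_k)\,dt+dB.
\end{equation}
Divide $[0,t_R]$ into intervals of length $\tau=c_0R^{1-a/2}$, the last one possibly shorter. Here $c_0$ is so small that no $r_i$ changes by more than $R/(4N)$ on such an interval.

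Suppose that $\ell\geq R/2$ at the beginning of an interval. Then some $r_k$ stays above $R/(4N)$ throughout it. Since $V_k(r_k)\leq2E$ and $R$ is large, we must have $a_k=a$, and so $|V_k'(r_k)|\leq CR^{a-1}$. By \eqref{balance}, $\ell-B$ varies by at most $CR^{a/2}$ on this interval.

There are at most $1+\delta c_0^{-1}R^{1-a/2}$ intervals. For small $\delta$ the bounds above add up to less than $R/4$. By induction over the intervals, $\ell\geq R/2$ on $[0,t_R]$. Hence
$$
P_{t_R}\big(x_R,\{\ell\geq R/2\}\big)-\mu\big(\{\ell\geq R/2\}\big)\longrightarrow1.
$$
On the other hand, if $\kappa'>\kappa$, then $\theta H(x_R)-ct_R^{\kappa'}\to-\infty$ for all $\theta,c>0$. So \eqref{rate} cannot hold with the exponent $\kappa'$.
\end{proof}

\section{Examples}

In the examples below, the length of the chain, the friction constants and the temperatures are arbitrary.

\begin{example}
Let $V_i(r)=V(r)=(1+r^2)^{a/2}$ with $a\in(0,1)\cup(1,2)$. Condition $(\mathbf H_1)$ is clear, and
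$$
V''(r)=a(1+r^2)^{a/2-2}\big(1+(a-1)r^2\big).
$$
Thus $|V''(r)|\geq c\jb r^{a-2}$ for large $|r|$, and all zeros of $V''$ are simple. So $(\mathbf H_2)$ holds with $M=3$. The chain has a unique steady state. The convergence is exponential for $1<a<2$, and has the optimal exponent $a/(2-a)$ for $0<a<1$. For $a=1/2$, for instance, the rate is $\exp(-ct^{1/3})$.
\end{example}

\begin{example}
Let
$$
V_i(r)=\lambda_i(2+\tanh r)(1+r^2)^{a_i/2}-A_ie^{-(r-d_i)^2},
$$
where $\lambda_i>0$, $a_i\in(0,1)$ and $A_i,d_i\in\RR$. For small $\lambda_i$ and large $A_i$, this describes an asymmetric bond which can dissociate and is then held only by a weak tether. Condition $(\mathbf H_1)$ holds, and $|V_i''(r)|\geq c\jb r^{a_i-2}$ for large $|r|$. Since $V_i$ is real analytic and not affine, at every point some derivative of order at least two is non-zero. By compactness, $(\mathbf H_2)$ holds. By Theorem \ref{main}, the chain has a unique steady state, and the exponent of the convergence is determined by the softest bond, wherever it is located.
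\end{example}

\section{Appendix}

\subsection{Proof of Lemma \ref{reg}}

(i) Let $X_0$ be the drift vector field. Let $\mathcal P$ be the ring of smooth functions which, together with all their derivatives, grow at most polynomially. Let $\mathcal M$ be the $\mathcal P$-module generated by $\partial_{p_1}$ and its iterated brackets with $X_0$ and $\partial_{p_1}$. Then $\mathcal M$ is closed under brackets and under bracketing with $X_0$.

Let $i\leq N-1$, and suppose that $\mathcal M$ contains $\partial_{p_j}$ for $j\leq i$ and $\partial_{r_j}$ for $j<i$. Modulo these fields, $[\partial_{p_i},X_0]$ equals $-\partial_{r_i}$. So $\partial_{r_i}\in\mathcal M$. Bracketing $X_0$ repeatedly with $\partial_{r_i}$, we obtain
$$
V_i^{(m)}(r_i)(\partial_{p_i}-\partial_{p_{i+1}})\in\mathcal M,\qquad m\geq2.
$$
By $(\mathbf H_2)$, the reciprocal of $\sum_{m=2}^M(V_i^{(m)})^2$ belongs to $\mathcal P$. Hence $\partial_{p_{i+1}}\in\mathcal M$. By induction, $\mathcal M$ contains all coordinate fields. It follows that finitely many of the generators $U_j$ of $\mathcal M$ satisfy
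$$
v(x):=\inf_{|e|=1}\sum_j(U_j(x)\cdot e)^2\geq c\jb x^{-C}.
$$

We now use the theorem of Kusuoka and Stroock \cite[Section 3]{KS}. It applies to equations whose coefficients have bounded derivatives of all positive orders. If $v>0$ everywhere, then there is a transition density $q_t(x,y)$ which is smooth in $(t,x,y)$ for $t>0$, and for all $\beta$ and $n$,
$$
|\partial_x^\beta q_1(x,y)|\leq C\jb x^C\big(1\wedge v(x)\big)^{-C}\jb{y-x}^{-n}.
$$
This gives (i). It also shows that $P_t$ is strong Feller.

(ii) The use of the Gibbs measure in place of a control argument follows \cite{H1,CEHR}. We first show that for every $x$ and every non-empty open set $O$ there is $t>0$ with $P_t(x,O)>0$. By Girsanov's theorem, this property is unaffected if we change $\gamma_N$ and $T_N$ while keeping $\gamma_NT_N$ fixed. So for this purpose we may assume that the Gibbs measure at temperature $T_1$ is invariant.

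Let $Z$ be the zero set of $\int_0^\infty e^{-t}P_t(\cdot,O)\,dt$. Then $Z\cap O=\emptyset$, and $P_1(x,Z)=1$ for $x\in Z$. By invariance of the Gibbs measure, $P_1(\cdot,Z)=1_Z$ almost everywhere. The function $P_1(\cdot,Z)$ is continuous and the phase space is connected, so this function is constant. It vanishes almost everywhere on $O$. Hence $Z$ is empty, as claimed.

We return to the original parameters. Choose $x_1,y_1$ with $q_1(x_1,y_1)>0$. There are open balls $U\ni x_1$, $U'\ni y_1$ and $\delta>0$ such that $q_s\geq c$ on $U\times U'$ for $s\in[1,1+\delta]$. Choose $t_1>0$ with $P_{t_1}(y_1,U)>0$. Then $P_{t_1}(\cdot,U)>0$ near $y_1$. So $P_t(\cdot,U)>0$ on $U$ for $t\in t_1+[1,1+\delta]$. Finite sums of such times cover a half-line, and hence this holds for all large $t$.

Every point has a neighbourhood on which $P_s(\cdot,U)>0$ for some $s>0$. Therefore, if $K$ is compact and $t$ is large, the continuous function $P_{t-1}(\cdot,U)$ is positive on $K$. This proves (ii), with $\nu$ the normalized Lebesgue measure on $U'$. \qed

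\subsection{Proof of Theorem \ref{main2}}

We adapt the scaling argument of \cite{RT}. In the present case the natural time scale is long, and the end particles are overdamped on it. Let
$$
E=H(x),\qquad S=\lceil E^{1/a-1/2}\rceil,\qquad R=S\sqrt E,\qquad
\Gamma=\int_0^S(\gamma_1p_1^2+\gamma_Np_N^2)\,dt.
$$
Note that $R$ is comparable to $E^{1/a}$. We claim that there is $\delta>0$ such that for all large $E$,
\begin{equation}\label{diss}
\Gamma\geq\delta E/S\qquad\text{on}\quad
\Omega_\delta=\Big\{\sup_{t\leq S}\big(|W_1(t)|+|W_N(t)|\big)\leq\delta\sqrt E\Big\}.
\end{equation}

Since the noise is additive, \eqref{chain} can be solved path by path. Suppose that \eqref{diss} fails along a sequence of initial points and paths with $E\to\infty$ and $\delta\to0$. For $s\in[0,1]$ and $y\in\RR$ put
$$
\hat r_i(s)=r_i(Ss)/R,\qquad\hat p_i(s)=p_i(Ss)/\sqrt E,\qquad\hat F_i(y)=RE^{-1}V_i'(Ry).
$$
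By $(\mathbf H_1)$, we have $\hat F_i(0)\to0$ and $|\hat F_i(y)-\hat F_i(y')|\leq C|y-y'|^{a-1}$. Along a subsequence, $\hat F_i$ converges locally uniformly to a function $F_i^\infty$ with $F_i^\infty(0)=0$ and $yF_i^\infty(y)\geq c|y|^a$.

The rescaled path solves \eqref{chain} with forces $\hat F_i$, with friction constants $\gamma_bS$ for $b\in\{1,N\}$, and with driving paths that tend to zero uniformly. Its initial point is bounded, and also bounded away from zero. Variation of constants in the equations for $\hat p_1,\hat p_N$ and Gronwall's inequality show that the path is uniformly bounded. Moreover,
$$
S\int_0^1|\hat p_b|\,ds\leq C(S\Gamma/E)^{1/2}\longrightarrow0,\qquad b\in\{1,N\}.
$$
So the integrated friction terms tend to zero uniformly. By the Arzel\`a--Ascoli theorem, a subsequence converges uniformly to a solution $(\hat r,\hat p)$ of the chain with forces $F_i^\infty$ and without baths, and $\hat p_1\equiv0$. Then $F_1^\infty(\hat r_1)\equiv0$, so $\hat r_1\equiv0$ and $\hat p_2\equiv0$. Continuing along the chain, we find that the limit vanishes identically. This contradicts the lower bound on the initial point and proves \eqref{diss}.

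For $0<\lambda\leq1/(2\max\{T_1,T_N\})$, It\^o's formula shows that
$$
\exp\Big(\lambda H(x_t)-\lambda(\gamma_1T_1+\gamma_NT_N)t+\frac\lambda2\int_0^t(\gamma_1p_1^2+\gamma_Np_N^2)\,ds\Big)
$$
is a supermartingale. Let $\theta$ be small. On $\Omega_\delta$ we use $\lambda=\theta$ and \eqref{diss}. On its complement we use $\lambda=2\theta$, the Cauchy--Schwarz inequality and $\PP(\Omega_\delta^c)\leq Ce^{-cE/S}$. This gives
$$
\EE\, e^{\theta H(x_S)}\leq Ce^{\theta E+CS-cE/S}\leq e^{-S}e^{\theta H(x)}
$$
for large $E$, because $a>1$ implies $E/S^2\to\infty$. We also have $P_1e^{\theta H}\leq Ce^{\theta H}$ everywhere.

We conclude with the state-dependent drift criterion \cite[Theorem 19.1.3]{MT}. Let $P$ be an irreducible aperiodic kernel, let $K$ be a petite set, and let $\mathcal W\geq1$ be bounded on $K$. Suppose that
$$
P^{n(x)}\mathcal W(x)\leq\varrho^{\,n(x)}\big(\mathcal W(x)+C1_K(x)\big)
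$$
for some $\varrho<1$ and some measurable integer-valued function $n\geq1$. Then $P$ has a unique invariant probability measure $\mu$, and $\|P^m(x,\cdot)-\mu\|_{\TV}\leq C\mathcal W(x)e^{-cm}$.

By Lemma \ref{reg}(ii), the criterion applies to $P=P_1$ and $\mathcal W=e^{\theta H}$. We take for $K$ a large sublevel set of $H$, with $n=1$ on $K$ and $n=S$ outside $K$. By uniqueness, $\mu P_t=\mu$ for all $t$. Since $\|P_t(x,\cdot)-\mu\|_{\TV}$ is non-increasing in $t$, the theorem follows. \qed

\end{document}
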